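\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Coro}{Corollary}[section]
\newtheorem{Rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\AH}{\mathbb{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Spatial asymptotics and ancient solutions of critical heat flow on $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the bounded nonnegative ancient solutions of $u_t=\Delta u+u^5$ on $\R^3$, with no hypothesis on
energy, symmetry, or behavior at spatial infinity. Up to translations and scaling there are five: zero, the
spatially constant solution, the positive equilibrium, and the two orbits leaving that equilibrium. In
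particular, those that depend on $x$ have spatial asymptotic expansions of every order. We deduce a parabolic
form of Schoen's Harnack inequality that holds for all positive local solutions.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the energy-critical heat equation in three space dimensions,
\begin{equation}\label{eq:heat}
u_t=\Delta u+u^5 .
\end{equation}
Solutions are always classical and nonnegative. A solution is {\em ancient} if it is defined on
$\R^3\times(-\infty,0]$, and {\em entire} if it is defined on $\R^3\times\R$. If $u$ is a solution, then so is
each of its {\em rescalings} $\rho^{1/2}u(x_0+\rho x,t_0+\rho^2t)$. The positive equilibria on $\R^3$ are the
{\em bubbles}
\[
W_{\lambda,\xi}(x):=\lambda^{-1/2}W\Big(\frac{x-\xi}{\lambda}\Big),\qquad
W(x):=\Big(1+\frac{|x|^2}{3}\Big)^{-1/2}.
\]
With $r=|x|$ and $\theta=x/|x|$, they have the expansion
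\begin{equation}\label{eq:expansion}
W_{\lambda,\xi}(x)=\frac{\sqrt{3\lambda}}{r}+\frac{\sqrt{3\lambda}\;\xi\cdot\theta}{r^2}
+\frac{a_3(\theta)}{r^3}+\cdots\quad\hbox{as }|x|\to\infty .
\end{equation}
McOwen and Topalov \cite{MT} proposed functions with such expansions as a phase space for nonlinear heat flows.
To recall their spaces, fix a smooth radial function $0\le\zeta\le1$ that equals $1$ on the ball $B_1$ and is
supported in $B_2$.

\medskip
\noindent{\em Definition of $\AH^{m,p}_{1,N}$.} Take $1<p<\infty$ and integers $m>3/p$, $N\ge1$, $N^*$ with
$N-1<N^*-3/p\le N$. The elements of $\AH^{m,p}_{1,N}$ are the functions
$(1-\zeta)\sum_{k=1}^{N^*}a_k(\theta)r^{-k}+f$ with $a_k\in H^{m+1+N^*-k,p}(S^2)$ and
$(1+r)^N\partial^\alpha f\in L^p$ for $|\alpha|\le m$.

\medskip
It is shown in \cite{MT} that the heat semigroup acts on these spaces and conserves $a_1$ and $a_2$, and that a
model equation with absorption has an equilibrium in them. This raises two general questions. Does a nonlinear
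heat flow select such expansions by itself, when nothing is assumed at spatial infinity? And what part do the
equilibria play in the dynamics? We answer both for the bounded ancient solutions of \eqref{eq:heat}. These
include all limits of bounded solutions as $t\to\infty$ and all bounded limits of rescalings. Among the
nonlinearities $u^q$ on $\R^3$, only $q=5$ admits positive equilibria of order $1/r$, by \cite{GS} and
Pohozaev's identity.

The operator $\LL:=\Delta+5W^4$ has one positive eigenvalue $\omega$, with eigenfunction $Y>0$. It gives rise to
two solutions $W^\pm=W\pm e^{\omega t}Y+O(e^{2\omega t})$, $t\to-\infty$. The solution $W^-$ decreases to zero,
while $W^+$ increases and becomes unbounded (see Appendix \ref{sec:unstable}). Our main result is a Liouville
theorem.

\begin{Th}\label{th:main}
Every bounded ancient solution of \eqref{eq:heat} is a rescaling of one of
\[
0,\qquad (-4t)^{-1/4},\qquad W,\qquad W^+,\qquad W^- .
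\]
Every bounded entire solution is a rescaling of $0$, $W$, or $W^-$.
\end{Th}

\begin{Coro}\label{co:asymptotics}
If a bounded ancient solution $u$ depends on $x$, then there is a bubble such that $u(t)-W_{\lambda,\xi}$ is a
Schwartz function for every $t$. Hence $u(t)\in\AH^{m,p}_{1,N}$ for all $m,p,N$, with the expansion
\eqref{eq:expansion}. In particular, $a_1$ and $a_2$ determine the equilibrium from which $u$ issues.
\end{Coro}

For exponents below the Sobolev exponent, positive ancient solutions are spatially constant. This follows from
Quittner's Liouville theorem \cite{Q21} together with \cite{PQS} and \cite{MZ}. Theorem \ref{th:main} is the
corresponding statement at the Sobolev exponent in dimension three, and a parabolic counterpart of the theorem of
Caffarelli, Gidas and Spruck \cite{CGS}. The classification results at this exponent that we know of require a
self-similar bound, radial symmetry, or control of the energy. The closest is that of Collot, Merle and
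Rapha\"el \cite{CMR1}, who characterize $W^\pm$ among the solutions near $W$ in $\dot H^1(\R^d)$, $d\ge7$. See
also \cite{Aryan,KM} for the resolution into bubbles. A bounded solution may have infinite energy, and the main
difficulty is to show that the equation itself limits the number of bubbles.

Our second theorem is local. We write $Q_R:=\overline B_R\times[-R^2,0]$.

\begin{Th}\label{th:harnack}
There is a universal constant $C$ such that every positive solution of \eqref{eq:heat} on
$\overline B_R\times[-R^2,\tau]$, $\tau>0$, satisfies
\[
u(0,0)\le C\Big(\tau^{-1/4}+\frac{1}{R\,\inf_{Q_R}u}\Big).
\]
\end{Th}

For equilibria this is Schoen's inequality $u(0)\inf_{B_R}u\le C/R$ (cf.\ \cite{LZ}). The bubbles show that the
infimum cannot be dropped, in contrast with the subcritical estimates of \cite{PQS}. As a by-product, interior
blow-up in any domain is of type I, which Wang and Wei \cite{WW} proved for $d\ge7$ and left open for $d=3$. The
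theorem also turns spatial asymptotics of the data into bounds for large time.

\begin{Coro}\label{co:global}
Let $u$ be a solution on $\R^3\times[0,\infty)$ with $u(x,0)\ge c|x|^{-\gamma}$, $c>0$, for all large $x$ in some
open cone. Then $u\le Ct^{(\gamma-1)/2}$ for $|x|\le\sqrt t$, $t\ge1$. If $\gamma=1$, for instance if
$u(0)\in\AH^{m,p}_{1,N}$ and $a_1\not\equiv0$, then every sequence $t_n\to\infty$ has a subsequence along which
$u(x,t_n+t)$ converges locally uniformly to a rescaling of $0$, $W$, or $W^-$.
\end{Coro}

\noindent The exponent is attained for $1<\gamma<2$ by the solutions constructed in \cite{dPMW}.

\begin{Rem}
For the absorbing model $u_t=\Delta u+\varphi-\psi u^3$, $\psi\ge0$, the stability question posed in \cite{MT}
has a short answer. If $u_*$ is the equilibrium, the maximum principle gives
$|u(t)-u_*|\le e^{t\Delta}|u(0)-u_*|=O(t^{-1/2})$. On the other hand,
$a_3(t)=a_3(0)+t\Delta_\theta a_1$ by \cite{MT}, so $u_*$ is unstable in the norm of $\AH^{m,p}_{1,N}$ when
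$N\ge3$.
\end{Rem}

In Section \ref{sec:elliptic} we study functions that nearly solve the equilibrium equation. We start from a
theorem of Figalli and Glaudo \cite{FG} and use Pohozaev's identity in the manner of Schoen. The resulting energy
inequality is of \L ojasiewicz type, as in \cite{Brendle}. Section \ref{sec:past} contains the main new step.
Once a solution is close to a bubble, a Gaussian average of $u/|x|$ is almost monotone throughout its past. This
is a rigorous one-sided form of the matching condition in the formal analysis of Fila and King \cite{FK}. It
yields a Harnack inequality wherever $\iint u_t^2$ is small. In Section \ref{sec:ancient} we insert that
inequality into the ``good time'' argument of Quittner \cite{Q16,Q21}, where it replaces the nonexistence of
equilibria, and we prove the results above. The appendices contain the quoted theorems and standard tools. The
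proof uses the dimension through $H^2\subset C^{1/2}$, and we make no claim for $d\ge4$ or for unbounded ancient
solutions.

We use the notation
\[
e(u):=\tfrac12|\nabla u|^2-\tfrac16u^6,\quad E(u):=\int e(u),\quad E_*:=E(W),\quad
G:=\frac1{4\pi|x|},\quad\Lambda:=x\cdot\nabla+\tfrac12 .
\]

\section{Approximate equilibria on $\R^3$}\label{sec:elliptic}

In this section $v\ge0$ is a $C^2$ function supported in $\overline B_2$. We set
\begin{equation}\label{eq:fNh}
f:=\Delta v+v^5,\qquad\N:=\|f\|_2,\qquad h:=v-G*v^5=-G*f .
\end{equation}
Since $\int v^5=\int f$, the usual potential estimates and an integration by parts give
\begin{equation}\label{eq:basic}
\begin{gathered}
\|h\|_{C^{1/2}}+\|\nabla h\|_2+\|\nabla h\|_6+\|v^5\|_1+\|v\|_{5/2}\le C\N,\\
\|\nabla v\|_2^2=3E(v)+\tfrac12\textstyle\int vf\le3E(v)+C\N^2 .
\end{gathered}
\end{equation}

\begin{Th}\label{th:elliptic}
For every $A>0$ there are $\eta,C>0$ with the following property. If $E(v)\le A$ and $0<\N\le\eta$, then there
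are $k\ge0$ bubbles $W_i=W_{\lambda_i,\xi_i}$ with $|\xi_i|\le2$ such that, with
$d_{ij}:=|\xi_i-\xi_j|+\lambda_i+\lambda_j$,
\begin{enumerate}
\item[(a)] $\|\nabla(v-\sum W_i)\|_2\le C\N$ and $(2\|v\|_\infty)^{-1}\le\sqrt{\lambda_i}\le C\N$;
\item[(b)] $v\le C(\sum W_i+\N)$;
\item[(c)] $\sqrt{\lambda_j}\le C\N d_{ij}$ for $i\ne j$, and $h(\xi_i)\le C\N^2$;
\item[(d)] $|E(v)-kE_*|\le C\|v\|_1^{1/8}\N^{15/8}$.
\end{enumerate}
\end{Th}

\begin{proof}
{\em Proof of (a):} Let $\Gamma:=\|f\|_{\dot H^{-1}}=\|\nabla h\|_2\le C\N$. By \eqref{eq:basic} and
Proposition \ref{pr:FG}, there are $k\le C$ bubbles such that $\phi:=v-\sum W_i$ satisfies
\begin{equation}\label{eq:FG}
\|\nabla\phi\|_2+\sum_{i\ne j}\int W_i^5W_j\le C\Gamma .
\end{equation}
Outside $B_2$ we have $W_i\le|\phi|$. Comparing $L^6$ norms there gives $|\xi_i|\le2$ and
$\sqrt{\lambda_i}\le C\Gamma$. Since $\|\phi\|_6$ is small, Chebyshev's inequality shows that
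\begin{equation}\label{eq:core}
v\ge\tfrac12\lambda_i^{-1/2}\quad\hbox{on at least nine tenths of }B_{\lambda_i}(\xi_i).
\end{equation}

\medskip\noindent
{\em Proof of (b):} By the inequalities of H\"older, Hardy and Sobolev, $G*\phi^4\le C\Gamma^4$. The triangle
inequality gives $G(x-y)G(y-z)\le G(x-z)\big(G(x-y)+G(y-z)\big)$. Since $W_i=G*W_i^5$, the function
$\Sigma:=\sum W_i+\N$ therefore satisfies $G*(\phi^4\Sigma)\le C\Gamma^4\Sigma$. Now $v=G*v^5+h$ and
$v^5\le C\sum W_i^5+C\phi^4(v+\Sigma)$. Hence the finite number $M:=\sup v/\Sigma$ satisfies
$M\le C+C\Gamma^4(M+1)$, and so $M\le C$.

\medskip\noindent
{\em Proof of (c):} Order the bubbles so that $\lambda_1\le\dots\le\lambda_k$. It suffices to prove the first
inequality for $j>i$, and we use induction on $i$. Translate $\xi_i$ to the origin and put
\[
\lambda:=\lambda_i,\quad b:=\sum_{j>i}\frac{\sqrt{\lambda_j}}{d_{ij}},\quad H:=b+\N,\quad
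K:=(\sqrt\lambda\,H)^{-1/2},\quad R:=K\lambda .
\]
On $B_\lambda$ we have $W_j\ge c\sqrt{\lambda_j}/d_{ij}$, so \eqref{eq:FG} gives $K^{-2}\le C\N$. Thus $K$ is
large. For every $j\ne i$,
\[
d_{ij}\ge c\sqrt\lambda/H=cKR\qquad\hbox{and}\qquad\sqrt{\lambda_j}/d_{ij}\le CH .
\]
This holds by the definition of $b$ if $j>i$, and by the induction hypothesis if $j<i$. It follows that
$W_j\le CH$ on $B_{4R}$, whereas $W_i\ge cKH$ there. By (b), $v\le CW_i$ on $B_{4R}$.

Let $\zeta_R:=\zeta(\cdot/R)$ and $\mu:=v^5\zeta_R$. Write $v=G*\mu+g_1+g_2+h$, where $g_1$ and $g_2$ are the
Newtonian potentials of the parts of $v^5-\mu$ inside and outside $B_{4R}$. Symmetrizing the double integral
shows that $\int\mu\,\Lambda(G*\mu)=0$. Consequently
\begin{equation}\label{eq:pohozaev}
\int\mu\,\Lambda(g_1+g_2+h)=\int\mu\,\Lambda v=-\frac16\int v^6\,x\cdot\nabla\zeta_R
=O(K^{-3})=O\Big(\frac{\sqrt\lambda\,H}{K}\Big).
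\end{equation}
From $v\le CW_i$ and \eqref{eq:core} we obtain
\[
\int\mu\asymp\sqrt\lambda,\quad\int|x|^{1/2}\mu+\big\||x|\mu\big\|_{6/5}\le C\lambda,\quad
\int|x|\mu\le C\lambda^{3/2},\quad|g_1|+R|\nabla g_1|\le\frac{CH}{K}.
\]
Together with \eqref{eq:basic}, this gives $\int\mu\Lambda h=\frac12h(0)\int\mu+O(\lambda\N)$. The function $g_2$
is nonnegative and harmonic in $B_{4R}$, so $|\nabla g_2|\le Cg_2(0)/R$ in $B_{2R}$. Dividing
\eqref{eq:pohozaev} by $\frac12\int\mu$, we find
\begin{equation}\label{eq:balance}
h(0)+\big(1+O(K^{-1})\big)g_2(0)=O\big(H/K+\sqrt\lambda\,\N\big).
\end{equation}
Since $d_{ij}\ge cKR$, at least half of $B_{\lambda_j}(\xi_j)$ lies outside $B_{4R}$. Hence \eqref{eq:core}
gives $g_2(0)\ge cb$. As $|h|\le C\N$ and $K$ is large, \eqref{eq:balance} implies $b\le C\N$, which is the
induction step. Then $H/K=\lambda^{1/4}H^{3/2}\le C\N^2$, and \eqref{eq:balance} also gives $h(0)\le C\N^2$.

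\medskip\noindent
{\em Proof of (d):} Let $q:=\sum\sqrt{\lambda_i}$. Taylor's formula at $v$ gives $E(\sum W_i)=E(v)+O(\Gamma^2)$.
Moreover, by (c),
\[
\Big|E\Big(\sum W_i\Big)-kE_*\Big|\le C\sum_{i\ne j}\int W_i^5W_j
\le C\sum_{i\ne j}\frac{\sqrt{\lambda_i\lambda_j}}{d_{ij}}\le Cq\N .
\]
Next, $\Gamma^2=-\int fh\le C\N(\|v\|_2+\|v^5\|_1)\le C\N(\|v\|_2+q+\Gamma^5)$, and the last term can be
absorbed. To estimate $q$, take $r:=\|v\|_2/\N$. By \eqref{eq:core} we have $r\ge\lambda_i$, and so
\[
c\sqrt{\lambda_i}\le\int(f-\Delta v)\,\zeta\Big(\frac{x-\xi_i}{r}\Big)dx
\le C\big(\N r^{3/2}+\|v\|_2\,r^{-1/2}\big)\le C\|v\|_2^{3/4}\N^{1/4}.
\]
Since $\|v\|_2\le C\N$, we conclude that $|E(v)-kE_*|\le C\|v\|_2^{3/4}\N^{5/4}$. Finally, use
$\|v\|_2\le\|v\|_1^{1/6}\|v\|_{5/2}^{5/6}$ and \eqref{eq:basic}.
\end{proof}

\section{The flow in the past of an equilibrium}\label{sec:past}

In this section we show that a solution which is close to $W$ on a large cylinder retains the size and the energy
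of $W$ at all larger scales. For a solution on $Q_R$ and $r\le R/2$ we put
\[
\Pi(r):=r\inf_{Q_r}u,\qquad\Theta(r):=\int e\big(u(x,-r^2)\big)\,\zeta(x/r)\,dx .
\]
We allow $R=\infty$, in which case $u$ is ancient. We also write $u^\rho:=\rho^{1/2}u(\rho x,\rho^2t)$.

\begin{Th}\label{th:past}
Let $u_n$ be uniformly bounded solutions on $Q_{R_n}$, $R_n\to\infty$, that converge locally uniformly to $W$.
If $r_n\to\infty$ and $r_n/R_n\to0$, then $\Pi_n(r_n)\le11$ and $\Theta_n(r_n)\ge E_*/2$ for all large $n$.
\end{Th}

The proof is preceded by two lemmas and a proposition. Given a solution $u$, we apply the notation
\eqref{eq:fNh} to $v:=\zeta u(t)$, and we set
\[
\RR(t):=h(0)_++\int|x|\,v^5,\qquad P(t):=\int x\,e(v).
\]

\begin{Lem}\label{le:test}
Let $u$ be a solution on $B_R\times J$, $R\ge3$. Let $\psi(r,t)$ be smooth and even in $r$, with
$\psi_t+\psi_{rr}=0$ and $|\psi|+|\psi_{rr}|\le M$. Let $\sigma>0$ be such that $\psi(0,t)>\sigma$ and
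$\psi\le\sigma$ for $r\ge R/2$. Then $\Psi:=(\psi(|x|,t)-\sigma)_+/|x|$ satisfies
\[
\frac{d}{dt}\int u\Psi\ge\int(u^5-v^5)\Psi-CM\,\RR\qquad\hbox{in }\mathcal D'(J).
\]
\end{Lem}

\begin{proof}
Put $\beta:=\psi(0,t)-\sigma$. By Kato's inequality, $\Psi_t+\Delta\Psi\ge-4\pi\beta\delta_0$. The left side is
therefore at least $\int u^5\Psi-4\pi\beta u(0,t)$. Now use $4\pi u(0,t)=\int v^5/|x|+4\pi h(0)$ and
$\big|\Psi-\beta/|x|\big|\le M|x|$.
\end{proof}

\begin{Lem}\label{le:atom}
Let $I$ be an open interval, let $\e_n\to0$, and let $u_n$ be solutions on $B_3\times I$ with
$u_n\le A/\e_n$ and $\int_{B_3}u_n(t)\le A\e_n$. Suppose that $u_n\to0$ locally uniformly in
$(B_3\setminus\{0\})\times I$, and that $E(\zeta u_n(t))\to E_0>0$ for each $t\in I$. Then $E_0=E_*$. Moreover,
on each compact interval $J\subset I$ we have $\sup_J|P_n|\to0$ and, for large $n$,
\begin{gather}
u_n+|\nabla u_n|\le C\e_n\quad\hbox{for }1\le|x|\le2,\label{eq:annulus}\\
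\int_J\N_n^2\le C\e_n^2,\qquad\int_J|P_n'|\le C\e_n,\qquad
\int_J\RR_n\le C\e_n\big(\e_n+\sup_J|P_n|\big)^{1/2}.\label{eq:atom}
\end{gather}
\end{Lem}

\begin{proof}
We drop the index $n$ and work on a compact interval $J'\subset I$ whose interior contains $J$. Away from $x=0$,
$u$ solves a linear heat equation with the bounded potential $u^4$. Interior estimates and the $L^1$ bound then
give \eqref{eq:annulus}, so that $\|v_t-f\|_2\le C\e$. Hence $D:=E(v)-E_0$ satisfies
\begin{equation}\label{eq:D}
D'=-\int fv_t\le-\tfrac12\N^2+C\e^2 .
\end{equation}
It follows that $D\to0$ uniformly on $J'$ and that $\int_{J'}\N^2\to0$. By Theorem \ref{th:elliptic}(d),
$E_0=kE_*$ with $k\ge1$. At every time with $\N\le\eta$ there are exactly $k$ bubbles, and
$|D|\le C\e^{1/8}\N^{15/8}$. So if $M$ is large, \eqref{eq:D} gives
\[
D'\le-c\min\big(1,\;\e^{-2/15}|D|^{16/15}\big)\quad\hbox{whenever }|D|\ge M\e^2 .
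\]
Thus $\{D\ge M\e^2\}$ is an initial segment of $J'$ and $\{D\le-M\e^2\}$ is a final segment. Integrating the
inequality shows that their lengths are at most $CM^{-1/15}+o(1)$. For large $M$ they miss $J$, and then
\eqref{eq:D} gives $\int_J\N^2\le C\e^2$.

Choose a time in $J$ at which $\N\le C\e$. At this time $\xi_i\to0$, since $u\to0$ away from the origin. By
Theorem \ref{th:elliptic}(a), $\sqrt{\lambda_i}\asymp\e$. If $k\ge2$, part (c) would give $1\le Cd_{12}\to0$.
Hence $k=1$.

Next, $P'=-\int xfv_t-\int v_t\nabla v$. By \eqref{eq:basic}, $|P'|\le C(\N+\e)(1+\N)$, which gives the second
estimate in \eqref{eq:atom}. When $\N\le\eta$ we have $P=E_*\xi_1+O(\N)$. So $P\to0$ at the time chosen above,
and therefore uniformly on $J$. When $\N\le\eta$, Theorem \ref{th:elliptic} and \eqref{eq:basic} also give
$h(0)\le C\N^2+C\N|\xi_1|^{1/2}$ and $\int|x|v^5\le C\N(|\xi_1|+\N)$. When $\N>\eta$, we have
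$\RR\le C\N\le C\N^2$ by \eqref{eq:basic}. In both cases $\RR\le C(\N^2+\N^{3/2}+\N|P|^{1/2})$, and the last
estimate follows.
\end{proof}

The next proposition describes sequences for which the product of the supremum and the infimum is bounded. Its
first step is in the spirit of the analysis of defect measures in \cite{WW}.

\begin{Prop}\label{pr:blowdown}
Let $u_n$ be solutions on $Q_{R_n}$, $R_n\to\infty$. Suppose that $\e_n\to0$, $u_n\le A/\e_n$, and
$\Pi_n(r)\le A\e_n$ for $0<r\le1$. Then there are $x_0\in\R^3$ and $t_0\in[-\infty,0]$ such that, along a
subsequence,
\begin{enumerate}
\item[(a)] $u_n\to0$ in $L^2_{\rm loc}(\R^3\times(-\infty,0))$, and locally uniformly where $x\ne x_0$;
\item[(b)] $e(u_n(t))$ converges in $\mathcal D'(\R^3)$ to $E_*\delta_{x_0}$ for $t<t_0$, and to $0$ for
$t_0<t<0$.
\end{enumerate}
If also $\liminf\Theta_n(r)>0$ for each $r\in(0,1)$, then $x_0=0$, $t_0=0$, and Lemma \ref{le:atom} applies on
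every $I\Subset(-\infty,0)$.
\end{Prop}

\begin{proof}
{\em The limit of the energy:} All bounds below are on compact subsets of $\{t<0\}$. By Lemma \ref{le:mass}(a)
and scaling,
\begin{equation}\label{eq:mass}
\sup_t\int u_n+\iint u_n^5\le C\e_n .
\end{equation}
Hence $\sup_t\int u_n^2+\iint u_n^6\le C$, and $u_n\to0$ in $L^2_{\rm loc}$ by interpolation. By
\eqref{eq:caccioppoli}, $\nabla u_n$ and $\partial_tu_n$ are bounded in $L^2_{\rm loc}$. For
$\varphi\in C_c^\infty(\R^3)$, \eqref{eq:energy} now bounds both the supremum and the variation of
$t\mapsto\int e(u_n)\varphi$ by $C\|\varphi\|_{C^1}$. By Helly's theorem, along a subsequence $e(u_n(t))$
converges to a distribution $\mu_t$ for every $t<0$. From \eqref{eq:virial} we obtain
\begin{equation}\label{eq:slices}
u_n^6\,dx\,dt\rightharpoonup3\mu_t\,dt,\qquad
\int_{B_K}\big(|\nabla u_n|^2+u_n^6\big)\le C_K\big(1+\|\partial_tu_n\|_{L^2(B_{2K})}\big).
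\end{equation}

Consider any sequence of time slices along which $\|\partial_tu_n\|_{L^2(B_{2K})}$ is bounded. These slices tend
weakly to zero in $H^1(B_K)$. By \eqref{eq:virial}, $|\nabla u_n|^2$ and $u_n^6$ have the same limit measure in
$B_K$, along a subsequence. By Sobolev's inequality, this measure assigns to each Borel set either $0$ or at least
a fixed positive amount. It is therefore a finite sum of atoms. The same is then true of any limit of the stress
tensors $\T(u_n)$ in \eqref{eq:energy}. But $\operatorname{div}\T(u_n)=\partial_tu_n\nabla u_n$ is bounded in
$L^1$, so this limit has a measure as its divergence, and hence it vanishes.

By \eqref{eq:slices}, the times at which $\|\partial_tu_n\|_{L^2(B_{2K})}>M$ contribute at most $C/M$ to
$\iint|\T(u_n)|$. We conclude that $\int\T(u_n):D^2\varphi\to0$ in $L^1_{\rm loc}(dt)$. By \eqref{eq:energy},
$\mu_t$ is nonincreasing in $t$. By Fatou's lemma and the previous paragraph, $\mu_t$ is a locally finite sum of
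positive atoms for almost every $t$, and then for every $t$ by monotonicity. By \eqref{eq:slices} and Lemma
\ref{le:epsreg}(b), $u_n\to0$ locally uniformly off the support of $\mu_t\,dt$.

\medskip\noindent
{\em The mass of an atom:} Fix a point, say the origin, and let $\vartheta(t):=\mu_t(\{0\})$. Given $\tau>0$,
take $\ell$ so small that $\mu_{-\tau}$ has no atom in $\overline B_{3\ell}\setminus\{0\}$. Then
$E(\zeta u_n^\ell(t/\ell^2))\to\vartheta(t)$ for $-\tau<t<0$. The corresponding $\N$ is at most
$\ell\|\partial_tu_n(t)\|_{L^2(B_{2\ell})}+o(1)$. For almost every $t$ this is less than $\eta$ along a
subsequence, once $\ell$ is small. Theorem \ref{th:elliptic}(d) and \eqref{eq:mass} then show that $\vartheta(t)$
is an integer multiple of $E_*$. So $\vartheta$ is a nonincreasing step function. Lemma \ref{le:atom}, applied to
$u_n^\ell$ on the intervals where $\vartheta$ is constant, shows that its values there are $0$ or $E_*$. Thus each
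atom has mass $E_*$ on a half-line $(-\infty,t_0)$, and mass zero for $t>t_0$.

\medskip\noindent
{\em There is at most one atom:} Suppose that there are two atoms for $t\le t_1<0$. After a translation, which
preserves \eqref{eq:mass}, they are at $0$ and $x_1\ne0$. By \eqref{eq:atom}, the bound $\|v\|_2\le C\N$, and
\eqref{eq:mass}, there are times $s_n\in[t_1-1,t_1]$ with $\int_{B_2}u_n(s_n)/|x|\le C_1\e_n$. Let $\psi$ be the
bounded solution of $\psi_t+\psi_{rr}=0$, $t<s_n$, with $\psi(r,s_n)=\zeta(|r|)$. Then $\psi\ge c|t|^{-1/2}$ for
$r\le|x_1|+1$ and $t\le t_1-2$.

Fix a large $\tau$, and then a small $\sigma$ and a small $\ell$. Apply Lemma \ref{le:test} at the scale $\ell$ on
$[-\tau,s_n]$. By Lemma \ref{le:atom}, the error term has integral $o(\e_n)$. Near $x_1$ we use
$u_n^5\ge\e_nu_n^6/A$ and \eqref{eq:slices}. Dividing by $\e_n$ and letting $n\to\infty$, we obtain
\[
C_1\ge c\int_{-\tau}^{t_1-2}|t|^{-1/2}\,dt
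\]
with $C_1$ and $c$ independent of $\tau$. This is false for large $\tau$, which proves (a) and (b). The last
statement follows from (b) at the times $t=-r^2$ with $r$ small, together with \eqref{eq:mass}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:past}]
If $\Pi_n$ reaches $11$ in $(0,r_n]$, replace $r_n$ by the first radius at which it does. We still have
$r_n\to\infty$, because $W<\sqrt3/|x|$. So we may assume that $\Pi_n\le11$ on $(0,r_n]$, and it suffices to prove
that $\Pi_n(r_n)\le10$ and $\Theta_n(r_n)\ge E_*/2$ for large $n$. Whenever $\rho_n\to\infty$ and $\rho_n\le r_n$,
Proposition \ref{pr:blowdown} applies to $u_n^{\rho_n}$ with $\e_n=\rho_n^{-1/2}$.

Choose $\rho_1$ so that the function $\Theta$ of $W$ exceeds $\frac34E_*$ on $[\rho_1,\infty)$. We claim that
$\Theta_n>E_*/2$ on $[\rho_1,r_n]$ for large $n$. Otherwise there are first radii $\rho_n$ with
$\Theta_n(\rho_n)=E_*/2$, and $\rho_n\to\infty$. The last statement of Proposition \ref{pr:blowdown} then gives
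$\Theta_n(\rho_n)\to E_*$, which is a contradiction.

Consequently, Lemma \ref{le:atom} applies to every sequence $u_n^{\rho_n}$ as above. Arguing by contradiction, we
find $C$ and $\rho_0$ such that $u_n^\rho$ satisfies \eqref{eq:annulus} and \eqref{eq:atom} on $J=[-4,-1]$, with
$\e=\rho^{-1/2}$, for all large $n$ and all $\rho\in[\rho_0,r_n]$. We may increase $\rho_0$ without changing $C$.
From now on $\rho$ runs through the scales $2^{-j}r_n\ge\rho_0$, $j\ge1$.

Let $P^\rho$ and $\RR^\rho$ be the quantities associated with $u_n^\rho$. By \eqref{eq:annulus} at the scales
$\rho$ and $2\rho$, we have $2P^{2\rho}(-1)=P^\rho(-4)+O(1/\rho)$. Hence \eqref{eq:atom} gives
\[
2\,|P^{2\rho}(-1)|\le|P^\rho(-1)|+C\rho^{-1/2}.
\]
At the smallest scale, $P^\rho(-1)\to0$ as $n\to\infty$, because $W$ is radial. By induction,
$\sup_J|P^\rho|\le C\rho^{-1/2}$ at all scales. Therefore $\int_J\RR^\rho\le C\rho^{-3/4}$.

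Now consider
\[
q_n(t):=\int u_n(x,t)\Big(\frac{e^{-|x|^2/4|t|}}{\sqrt{\pi|t|}}-\frac1{100\,r_n}\Big)_+\frac{dx}{4\pi|x|}.
\]
This is $\rho^{1/2}$ times an integral of the same form for $u_n^\rho$. Lemma \ref{le:test} therefore gives
\[
q_n(-4\rho^2)\le q_n(-\rho^2)+C\rho^{-1/4}.
\]
At the smallest scale, $q_n(-\rho^2)\le\sqrt3+o(1)$, since $W<\sqrt3/|x|$. Summing over the scales, we obtain
$q_n(-r_n^2)\le\sqrt3+o(1)+C\rho_0^{-1/4}\le2$ if $\rho_0$ is large. Restricting the integral to $B_{r_n}$ gives
$q_n(-r_n^2)\ge\Pi_n(r_n)/5$. Hence $\Pi_n(r_n)\le10$.
\end{proof}

\begin{Coro}\label{co:harnack}
\begin{enumerate}
\item[(a)] Let $u_n$ be solutions on $Q_1$ with $u_n(0,0)\inf_{Q_1}u_n\to\infty$. Then the rescalings
$\tilde u_n$ of Lemma \ref{le:select} have a subsequence that converges to a bounded ancient solution $U$ with
$U(0,0)=1$. Moreover, $U(t)$ does not converge uniformly to a bubble as $t\to-\infty$.
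\item[(b)] There are universal constants $\delta,C>0$ such that every solution on $Q_d$ with
$\iint_{Q_d}u_t^2\le\delta$ satisfies $u(0,0)\inf_{Q_d}u\le C/d$.
\end{enumerate}
\end{Coro}

\begin{proof}
(a) By Lemma \ref{le:select}, $\tilde u_n\le2$ on $Q_{R_n}$ and $R_n\inf_{Q_{R_n}}\tilde u_n\to\infty$. In
particular $R_n\to\infty$, and a limit $U$ exists. Suppose that $U$ tends to a bubble as $t\to-\infty$. Translate
$\tilde u_n$ by times that tend slowly to $-\infty$, and apply one fixed rescaling. This produces a sequence as in
Theorem \ref{th:past}, on cylinders of size comparable to $R_n$. For this sequence $\Pi_n(r_n)\to\infty$ if
$r_n/R_n\to0$ slowly enough, which is a contradiction.

(b) By scaling we may take $d=1$. If the statement fails, there is a sequence as in (a) with
$\iint(\partial_tu_n)^2\to0$. This integral is invariant under rescaling. So $U$ is an equilibrium, and it is a
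bubble by Proposition \ref{pr:CGS}. This contradicts (a).
\end{proof}

\section{Equilibria and asymptotics of ancient solutions}\label{sec:ancient}

In this section we prove the results stated in Section \ref{sec:intro}. We begin with a bound on the Gaussian
energies $\E_{a,T}$ defined in \eqref{eq:gauss}.

\begin{Prop}\label{pr:energy}
There is a universal constant $C_*$ such that every bounded ancient solution satisfies $\E_{a,T}(t)\le C_*$ for
all $a\in\R^3$ and $t<T\le0$.
\end{Prop}

\begin{proof}
We may assume that $u>0$. For $L\ge1$ put
\[
M(L):=1+\sup\big\{\E_{a,T}(-L^2):|a|\le L,\ -L^2/2\le T\le0\big\},\qquad\iota(L):=\inf_{Q_L}u .
\]
Both $M$ and $1/\iota$ are nondecreasing. It suffices to bound $M$ along a sequence $L\to\infty$.

\medskip\noindent
{\em Choice of the scale:} In this step the constants depend on $u$. Since $u$ and its derivatives are bounded,
we have $M(L)\le CL^3$, and also $|\nabla u|^2\le Cu$ because $u\ge0$. With $g:=e^{-|x|^2/8L^2}$, at the time
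$-2L^2$ we have
\[
0<\E_{0,0}(-2)\le C\int ug\le C\Big(\int u^8g^4\Big)^{1/8}\Big(\int g^{4/7}\Big)^{7/8}.
\]
Hence $\int ug^4\ge cL^{-21}$. Comparison with the linear heat flow gives $\iota(L)\ge cL^{-24}$. So
$L^{-28}M(L)/\iota(L)\to0$, and there are arbitrarily large $L$ at which this function is not exceeded later.
Rescale such an $L$ to $1$ and write $M:=M(1)$, $\iota:=\iota(1)$. Then
\begin{equation}\label{eq:doubling}
M(K)\le K^{28}M\quad\hbox{and}\quad\iota(K)\ge K^{-28}\iota\qquad\hbox{for all }K\ge1 .
\end{equation}

\medskip\noindent
{\em Choice of the time:} From now on the constants are universal. By Lemma \ref{le:gauss} and
\eqref{eq:doubling},
\[
\int_{-4}^{-2}\int_{B_1(x)}\big(u_t^2+|\nabla u|^2+u^2\big)\le C(1+|x|)^{28}M .
\]
Put $F:=(|\nabla u|^2+u^2)e^{-|x|^2/24}$, and fix a universal $K\ge2$ with
$\int_{-3}^{-2}\int_{|x|>K}F\le M/10$. Let $d\in(0,1]$. By Chebyshev's inequality and Lemma \ref{le:mass}(a),
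there is a time $t\in[-3,-2]$ at which
\[
\int_{|x|>K}\!F\le\frac M2,\quad\int_{B_{2K}}\!u_t^2\le CM,\quad
\int_{t-d^2}^t\int_{B_{3K}}\!u_t^2\le CMd^2,\quad\int_{B_{2K}}\!(u+u^5)\le C\iota .
\]
Take $d=cM^{-1/2}$, so that the third integral is at most $\delta$. Corollary \ref{co:harnack}(b) and
\eqref{eq:doubling} give $u(t)\le CM^{1/2}/\iota$ on $B_{2K}$. Hence $\int_{B_{2K}}(u^2+u^6)\le CM^{1/2}$, and
\eqref{eq:virial} gives $\int_{B_K}|\nabla u|^2\le CM^{3/4}$. For $|a|\le1$ and $-\frac12\le T\le0$ we have
$\E_{a,T}(-1)\le\E_{a,T}(t)\le\int F$. Therefore $M\le1+M/2+CM^{3/4}$, and $M\le C_*$.
\end{proof}

\begin{Prop}\label{pr:rigidity}
Let $u$ be a bounded ancient solution. Suppose that a sequence of its rescalings is uniformly bounded on
$\R^3\times(-\infty,0]$ and converges locally uniformly to a bubble. Then $u$ is a rescaling of $W$, $W^+$, or
$W^-$.
\end{Prop}

\begin{proof}
We may assume that the bubble is $W$. By Theorem \ref{th:past} with $R_n=\infty$, some member of the sequence
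satisfies $\Pi(r)\le11$ and $\Theta(r)\ge E_*/2$ for all large $r$. By forward uniqueness it suffices to treat
this member, which we again call $u$. Proposition \ref{pr:blowdown} and Lemma \ref{le:atom} apply to $u^\rho$ as
$\rho\to\infty$, with $\e=\rho^{-1/2}$, $x_0=0$, and $t_0=0$.

We first show that $u^\rho\to0$ near $|x|=1$ up to the time $t=0$. Let $\tau>0$, $\frac12\le|a|\le2$, and
$-2\tau\le T\le0$. The Gaussian energies of $u^\rho$ satisfy, uniformly in $(a,T)$,
\[
\E_{a,T}(-3\tau)\le\frac1\tau\int_{-4\tau}^{-3\tau}\E_{a,T}(t)\,dt\le E_*e^{-1/(64\tau)}+o(1).
\]
Here the Gaussian tails are controlled by Proposition \ref{pr:energy} and Lemma \ref{le:gauss}. For a small fixed
$\tau$, Lemma \ref{le:epsreg}(a) shows that $u^\rho$ is bounded for $\frac34\le|x|\le\frac32$ and
$-\tau\le t\le0$. Interior estimates give equicontinuity, so the convergence to zero extends to $t=0$.

Thus $|x|^{1/2}u\to0$ as $|x|\to\infty$ in $\Omega:=\{|x|\ge R_0,\ -|x|^2\le t\le0\}$. Take $R_0$ so large that
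$u^4\le\frac3{16}|x|^{-2}$ in $\Omega$. Then $C|x|^{-3/4}+\sigma|x|^{-1/4}$ is a supersolution of
$\partial_t-\Delta-u^4$ in $\Omega$. On $t=-|x|^2$ we have $u\le C/|x|$, by \eqref{eq:annulus}. Applying the
maximum principle and letting $\sigma\to0$, we obtain $u\le C|x|^{-3/4}$ in $\Omega$. By interior estimates,
\[
|\nabla^j\partial_t^ku|\le C|x|^{-3/4-j-2k}\qquad\hbox{for }|x|\ge2\sqrt{|t|}+2R_0 .
\]
Hence $u\in C^1((-\infty,0],\dot H^1)$ and $\frac d{dt}E(u)=-\|u_t\|_2^2$. Moreover, $(1-\zeta)u^\rho(t)\to0$ in
$\dot H^1$, uniformly for $t\in[-4,-1]$. By \eqref{eq:atom} and Theorem \ref{th:elliptic}(a), there are times
$t_k\to-\infty$ at which the $\dot H^1$ distance from $u(t_k)$ to the set of bubbles tends to zero. Now apply
Proposition \ref{pr:modulation}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
{\em Entire solutions:} Let $U\not\equiv0$ be bounded and entire. Proposition \ref{pr:energy} applies to all its
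time translates. By Lemma \ref{le:gauss} and scaling, $\iint U_t^2<\infty$ over $\R^3\times\R$. For each $k$,
choose $(x_k,t_k)$ with $t_k\le-k$ and $U(x_k,t_k)\ge\frac12\sup_{t\le-k}U$. Rescale at this point so that the
value there is $1$. The rescalings are at most $2$ for $t\le0$, and their time derivatives tend to zero in
$L^2(\{t\le0\})$. So a subsequence converges to a positive equilibrium, which is a bubble by Proposition
\ref{pr:CGS}. By Propositions \ref{pr:rigidity} and \ref{pr:unstable}, $U$ is a rescaling of $W$ or $W^-$. In
particular, $U(t)$ converges to a bubble as $t\to-\infty$.

\medskip\noindent
{\em Ancient solutions:} Let $u\not\equiv0$ be bounded and ancient, and put $S(t):=\sup_{s\le t}\|u(s)\|_\infty$.
If $|t|S(t)^4$ is bounded, then $u$ is a rescaling of $(-4t)^{-1/4}$ by Proposition \ref{pr:MZ}. Otherwise let
$t_n$ maximize $|t|S(t)^4$ over $[-n,0]$. Then $|t_n|S(t_n)^4\to\infty$ and $S(t_n/2)\le2S(t_n)$.

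Choose $(x_n,s_n)$ with $s_n\le t_n$ and $u(x_n,s_n)\ge S(t_n)/2$, and rescale so that the value there is $1$. The
rescalings are at most $4$ on $\R^3\times(-\infty,T_n]$, where $T_n\to\infty$. So a subsequence converges to a
bounded entire solution $U\not\equiv0$. By the first part, these rescalings converge to a bubble once they are
translated by times that tend slowly to $-\infty$. Proposition \ref{pr:rigidity} completes the proof.
\end{proof}

Corollary \ref{co:asymptotics} follows from Theorem \ref{th:main}, Proposition \ref{pr:unstable}, and
\eqref{eq:expansion}.

\begin{proof}[Proof of Theorem \ref{th:harnack}]
By scaling we may take $R=1$. If the theorem fails, there are solutions with $u_n(0,0)\inf_{Q_1}u_n\to\infty$ and
$\tau_nu_n(0,0)^4\to\infty$. Let $\tilde u_n\to U$ be as in Corollary \ref{co:harnack}(a). By that corollary and
Theorem \ref{th:main}, $U$ does not depend on $x$. Hence $U(\cdot,0)\equiv1$. On the other hand, $\tilde u_n$ is
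defined on $B_{R_n}\times[0,T_n]$, where $R_n\to\infty$ and $T_n\ge\tau_nu_n(0,0)^4\to\infty$. Passing to the limit
in Lemma \ref{le:mass}(b) gives $1\le(4\tau)^{-1/4}$ for every $\tau>0$, which is absurd.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:global}]
Comparison with the linear heat flow gives $u(x,s)\ge ct^{-\gamma/2}$ for $t\ge1$, $t/2\le s\le t$, and
$|x|\le2\sqrt t$. Apply Theorem \ref{th:harnack} at $(x,t)$ with $R=\sqrt{t/2}$, and let $\tau\to\infty$. If
$\gamma=1$, the functions $u(x,t_n+t)$ are bounded by one constant on sets that exhaust $\R^3\times\R$. Their
limits are therefore bounded entire solutions, and Theorem \ref{th:main} applies.
\end{proof}

\appendix

\section{Background on equilibria and Liouville theorems}\label{sec:background}

We state here the published results on which the proofs rest.

\begin{Prop}[\cite{CGS}]\label{pr:CGS}
Every nonnegative $C^2$ solution of $\Delta v+v^5=0$ on $\R^3$ is zero or a bubble.
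\end{Prop}

\begin{Prop}[{\cite[Corollary 3.4]{FG}}]\label{pr:FG}
For each integer $k\ge0$ there is a constant $C$ with the following property. If $0\le v\in\dot H^1(\R^3)$ and
$\big|\,\|\nabla v\|_2^2/\|\nabla W\|_2^2-k\big|\le\frac12$, then there are bubbles $W_1,\dots,W_k$ such that
\[
\Big\|\nabla\Big(v-\sum W_i\Big)\Big\|_2+\sum_{i\ne j}\int W_i^5W_j\le C\|\Delta v+v^5\|_{\dot H^{-1}} .
\]
\end{Prop}

\noindent The case $k=0$ follows by pairing $\Delta v+v^5$ with $v$ and using the sharp Sobolev inequality.

\begin{Prop}[\cite{MZ,CMR2}]\label{pr:MZ}
If an ancient solution of \eqref{eq:heat} satisfies $u\le C|t|^{-1/4}$, then $u$ does not depend on $x$.
\end{Prop}

\noindent This is the Liouville theorem of Merle and Zaag, in the form stated for the Sobolev exponent in
\cite{CMR2}. The exponent is restricted in its proof through the classification of bounded self-similar profiles
in \cite{GK85}, which includes the Sobolev exponent.

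We also use the spectral properties of $\LL$ (see e.g.\ \cite{DM}). Its spectrum in $L^2$ is
$(-\infty,0]\cup\{\omega\}$, the eigenvalue $\omega$ is simple, and $Y$ is a Schwartz function. Its kernel in
$\dot H^1$ is spanned by $\Lambda W$ and the $\partial_jW$. Fix $Z_0,\dots,Z_3\in C_c^\infty$ dual to this basis.
Then
\begin{equation}\label{eq:coercive}
\int\big(|\nabla\phi|^2-5W^4\phi^2\big)\ge c\|\nabla\phi\|_2^2-C\langle\phi,Y\rangle^2\quad
\hbox{if }\langle\phi,Z_j\rangle=0\hbox{ for all }j .
\end{equation}

\section{Auxiliary lemmas}\label{sec:auxiliary}

The lemmas in this appendix are standard, and we indicate their short proofs. The first is a form of the doubling
lemma of \cite{PQS}.

\begin{Lem}\label{le:select}
Let $u$ be a solution on $Q_1$ with $u(0,0)>0$. There is a point $(x_0,t_0)\in Q_1$ with
$M:=u(x_0,t_0)\ge u(0,0)$ such that $\tilde u:=M^{-1}u(x_0+M^{-2}x,\,t_0+M^{-4}t)$ is defined and at most $2$ on
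$Q_R$ for some $R\ge Mu(0,0)/2$.
\end{Lem}

\begin{proof}
Maximize $d\cdot u$, where $d:=1-\max(|x|,|t|^{1/2})$, and take $R:=d(x_0,t_0)M^2/2$.
\end{proof}

\begin{Lem}\label{le:mass}
\begin{enumerate}
\item[(a)] If $K\ge2$ and $u$ is a solution on $Q_{2K}$, then
\[
\sup_{-K^2\le t\le-2}\int_{B_K}u+\int_{-K^2}^{-2}\int_{B_K}u^5\le C_K\inf_{Q_1}u .
\]
\item[(b)] If $u$ is a solution on $\overline B_R\times[0,\tau]$ and $p_R$ is the Dirichlet heat kernel of $B_R$,
then $\int p_R(0,y,\tau)u(y,0)\,dy\le(4\tau)^{-1/4}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (a) follows from Duhamel's formula in $B_{2K}$, because the kernel is positive and the boundary term is
nonnegative. For (b), Jensen's inequality shows that $y(t):=\int p_R(0,\cdot,\tau-t)u(t)$ satisfies $y'\ge y^5$ on
$(0,\tau)$.
\end{proof}

Let $\T(u):=\nabla u\otimes\nabla u-e(u)I$, so that $\operatorname{div}\T(u)=u_t\nabla u$ for solutions. For
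$\varphi\in C_c^\infty(\R^3)$ we have
\begin{gather}
\int\big(|\nabla u|^2-u^6\big)\varphi=\int\big(\tfrac12u^2\Delta\varphi-uu_t\varphi\big),\label{eq:virial}\\
\frac d{dt}\int e(u)\varphi+\int u_t^2\varphi=-\int u_t\nabla u\cdot\nabla\varphi=\int\T(u):D^2\varphi .
\label{eq:energy}
\end{gather}
Integrating against cutoffs in time gives, for space-time domains $O'\Subset O$,
\begin{equation}\label{eq:caccioppoli}
\iint_{O'}\big(u_t^2+|\nabla u|^2\big)\le C\iint_O\big(u^2+u^6\big).
\end{equation}

For $\tau:=T-t>0$ put $g:=e^{-|x-a|^2/4\tau}$ and
$\mathcal Du:=u_t-\frac1{2\tau}\big((x-a)\cdot\nabla u+\frac u2\big)$. The Gaussian energy of Giga and Kohn
\cite{GK85,GK87} is
\begin{equation}\label{eq:gauss}
\E_{a,T}(t):=\int\hat e\,g\,dx,\qquad\hat e:=e(u)+\frac{u^2}{8\tau}.
\end{equation}
It is invariant under rescaling, and
\begin{equation}\label{eq:GK}
\partial_t(\hat eg)+|\mathcal Du|^2g
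=\operatorname{div}\Big(g\Big[\mathcal Du\,\nabla u+\frac{x-a}{2\tau}\,\hat e\Big]\Big).
\end{equation}

\begin{Lem}\label{le:gauss}
Let $u$ be a bounded ancient solution and let $T\le0$. Then $\E_{a,T}(t)=\int_t^T\!\int|\mathcal Du|^2g$. In
particular, $\E_{a,T}$ is nonincreasing, and it is positive if $u>0$. Moreover,
\[
\int_{T-2}^{T-1}\int_{B_1(a)}\big(u_t^2+|\nabla u|^2+u^2+u^6\big)\le C\big(1+\E_{a,T}(T-2)\big).
\]
\end{Lem}

\begin{proof}
The formula follows from \eqref{eq:GK}, since $\E_{a,T}(t)\to0$ as $t\to T$. If $\mathcal Du=0$ near $(a,T)$, then
$u(a,t)=c\tau^{-1/4}$, so $u(a,T)=0$. Next, with $s:=-\log\tau$, the function $I:=\tau^{-1}\int u^2g$ satisfies
\[
\tfrac12\,dI/ds=-2\E_{a,T}+\tfrac23\textstyle\int u^6g\ge-2\E_{a,T}+cI^3 .
\]
Since $I$ exists for all $s$, we have $cI^3\le2\E_{a,T}$. Integrating the identity bounds $\iint u^6g$. The
definitions of $\E_{a,T}$ and $\mathcal Du$ then bound the remaining terms.
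\end{proof}

\begin{Lem}[cf.\ \cite{CDZ}]\label{le:epsreg}
There is $\eta_0>0$ such that each of the following conditions implies $u(0,0)\le1$:
\begin{enumerate}
\item[(a)] $u$ is a bounded ancient solution and $\E_{a,T}(-2)\le\eta_0$ for all $(a,T)\in Q_1$;
\item[(b)] $u$ is a solution on $B_3\times(-3,1)$ and $\iint u^6\le\eta_0$.
\end{enumerate}
\end{Lem}

\begin{proof}
In both cases the integral of $|\mathcal Du|^2g$ over $(a,T)+Q_{1/4}$ tends to zero with $\eta_0$, uniformly for
$(a,T)\in Q_{1/4}$. In case (a) this is Lemma \ref{le:gauss}. In case (b), integrate \eqref{eq:GK} against
$\zeta$, starting from a suitable time in $[-2,-1]$, and use \eqref{eq:caccioppoli}. If the lemma were false,
Lemma \ref{le:select} applied on $Q_{1/4}$ would produce in the limit a bounded solution on a fixed cylinder with
$u(0,0)=1$ and $\mathcal Du=0$ for $(a,T)=(0,0)$. We saw above that this is impossible.
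\end{proof}

\section{The unstable manifold of the equilibrium}\label{sec:unstable}

The arguments here follow \cite{DM,CMR1}. We include them because \cite{CMR1} assumes $d\ge7$.

\begin{Prop}\label{pr:unstable}
There are unique solutions $W^\pm$ with $W^\pm-W\mp e^{\omega t}Y=O(e^{2\omega t})$ in $H^2$ as $t\to-\infty$.
Any solution with $\|u-W\|_{H^2}=O(e^{ct})$ for some $c>0$ is $W$ or a time translate of $W^\pm$. The solution
$W^-$ is entire and decreases to $0$, while $W^+$ is increasing and unbounded. The differences $W^\pm(t)-W$ are
Schwartz functions.
\end{Prop}

\begin{proof}
The function $\phi:=u-W$ solves $\phi_t=\LL\phi+F(\phi)$, where $F$ is at least quadratic on the algebra $H^2$.
The semigroup $e^{t\LL}$ is bounded on $H^2\cap Y^\perp$. For each $\alpha\in\R$, the equation
\[
\phi(t)=\alpha e^{\omega t}Y+\int_{-\infty}^te^{(t-s)\LL}F(\phi(s))\,ds
\]
has a unique solution of order $e^{\omega t}$ near $-\infty$, by contraction. Conversely, let $\phi=O(e^{ct})$ be
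a solution. By Duhamel's formula, its component in $Y^\perp$ is $O(e^{2ct})$. If $2c<\omega$, so is its component
along $Y$. After finitely many steps $2c>\omega$, and then $\phi$ solves the integral equation for some $\alpha$.

The negative part of $W^-$ is a subsolution of \eqref{eq:heat} that decays exponentially as $t\to-\infty$, so it
vanishes. The negative part of $\pm\partial_tW^\pm$ is $O(e^{2\omega t})$ in $L^2$, and its norm grows at most at
the rate $\omega+o(1)$. So it vanishes too. A bounded monotone solution converges to an equilibrium. Distinct
bubbles are not ordered, since they have the same $L^6$ norm. This gives the stated behavior of $W^\pm$.

Finally, $\phi_t=\Delta\phi+V\phi$ with $0\le V\le\omega/4$ for large $|x|$ and very negative $t$. Comparison
gives $|\phi|\le Ce^{\omega t/2-\sqrt\omega|x|/2}$ there. Linear estimates extend the exponential decay in $x$ to
later times and to all derivatives.
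\end{proof}

\begin{Prop}\label{pr:modulation}
Let $u\in C^1((-\infty,0],\dot H^1)$ be a bounded ancient solution with $\frac d{dt}E(u)=-\|u_t\|_2^2$. Suppose
that the $\dot H^1$ distance from $u(t_k)$ to the set of bubbles tends to zero for some $t_k\to-\infty$. Then $u$
is a rescaling of $W$, $W^+$, or $W^-$.
\end{Prop}

\begin{proof}
We have $E(u(t))\le E_*$ for all $t$. While $u$ is near the set of bubbles, the implicit function theorem gives
$u=\lambda^{-1/2}(W+\phi)((x-\xi)/\lambda)$ with $\langle\phi,Z_j\rangle=0$. Put $a:=\langle\phi,Y\rangle$. By
\eqref{eq:coercive} and $E(u)\le E_*$, we have $\|\nabla\phi\|_2\le C|a|$. In the time $ds=dt/\lambda^2$,
\[
\phi_s=\LL\phi+F(\phi)+\frac{\lambda_s}{\lambda}\Lambda(W+\phi)+\frac{\xi_s}{\lambda}\cdot\nabla(W+\phi).
\]
Pairing with the $Z_j$ gives $|\lambda_s|+|\xi_s|\le C\lambda|a|$. Since $Y$ is orthogonal to the kernel of $\LL$,
pairing with $Y$ gives $a_s=\omega a+O(a^2)$.

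So, going backward from $t_k$ with $k$ large, $|a|$ decays exponentially, the decomposition persists, and
$\lambda$ and $\xi$ converge. After a rescaling, $\|\nabla(u-W)\|_2=O(e^{ct})$ for some $c>0$. Then
$\int_{-\infty}^t\|u_t\|_2^2=E_*-E(u(t))=O(e^{2ct})$. Hence $u-W=O(e^{ct})$ in $L^2$, and in $H^2$ by parabolic
smoothing. Proposition \ref{pr:unstable} now applies.
\end{proof}

\end{document}
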